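# Minimum triangle partition of a simple polygon is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every simple polygon with n vertices can be partitioned into n − 2 triangles. We prove that it is strongly NP-hard to decide whether n − 3 triangles suffice, even for star-shaped polygons with no three collinear vertices. This settles a long-standing question on polygon decomposition. We also compute the minimum number of triangles in time 2^{O(n)}, and in time n^{O(r)} for r reflex vertices, and show that both bounds are optimal under the Exponential Time Hypothesis. If the triangle corners must come from a given finite set, the problem has a polynomial-time approximation scheme and a quasi-polynomial exact algorithm.

## 1. Introduction

A *partition* of a polygon P is a finite set of triangles with disjoint interiors whose union is P. The corners of the triangles may be arbitrary points, and may lie on sides of other triangles. A corner that is not a vertex of P is a *Steiner point*. Let ρ(P) be the minimum size of a partition.

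Throughout, P is a simple polygon with vertex set V, and n = |V|. Its coordinates are rational, and none of its angles equals π.

A triangulation gives ρ(P) ≤ n − 2, but Steiner points can do better. For example, the hexagon (−3,0), (3,0), (1,1), (2,2), (−2,2), (−1,1) splits into three triangles with a common corner at the origin.

### Previous work

Lingas [11] proved in 1982 that computing ρ is NP-hard for polygons *with holes*. For simple polygons, Asano, Asano and Pinter [3] gave an O(n³) algorithm in 1986 when Steiner points are forbidden. The case of simple polygons with Steiner points has remained open.

The analogous problems for other shapes are tractable in simple polygons, even with Steiner points. Chazelle and Dobkin [7] compute a minimum convex partition in O(n + r³) time. Abrahamsen, Blikstad, Nusser and Zhang [2] compute a minimum star partition in polynomial time, and call the open triangle problem "arguably the most basic of all problems of this type".

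Recently, Kleist and Scherzer [10] showed that optimal partitions may need irrational Steiner points, and that a triangulation is a 3-approximation. Da Fonseca [8] improved the factor to 5/3, and again recorded the existence of a polynomial exact algorithm as open.

### Results

**Theorem 1.** *It is NP-hard to decide whether a simple polygon P with n vertices has ρ(P) ≤ n − 3. This holds even if P is star-shaped and x-monotone, has no three collinear vertices, and has integer coordinates bounded by a polynomial in n.*

It is also NP-hard to approximate ρ within an additive error n^{1−ε} (Corollary 9).

The notation O\* hides a factor polynomial in the binary length of the input. ETH denotes the Exponential Time Hypothesis.

**Theorem 2.** *Let P have n vertices, of which r ≥ 1 are reflex. Then ρ(P) can be computed in time O\*(2^{O(n)}) and in time O\*(n^{O(r)}). Under ETH, it cannot be computed in time O\*(2^{o(n)}), nor in time O\*(f(r)·n^{o(r)}) for any function f.*

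The last theorem shows that the difficulty lies in locating the Steiner points. For a finite set Z ⊇ V of rational points, let ρ_Z(P) be the minimum size of a partition with all corners in Z.

**Theorem 3.** *Given P, Z and 0 < ε ≤ 1/2, a partition with corners in Z and at most (1+ε)ρ_Z(P) triangles can be computed in time O\*(|Z|^{O(log(1/ε))}). One with exactly ρ_Z(P) triangles can be computed in time O\*(|Z|^{O(log n)}).*

### Idea of the reduction

We attach a row of convex pockets to a convex polygon. An angle count shows that there is only one way to save a triangle. A polygonal path must start at a vertex, pass straight through consecutive reflex vertices, turn on an edge or diagonal of each intermediate pocket, and end exactly at a vertex. We design the pockets so that each choice of diagonals adds a prescribed number to a parameter of the path. Hitting the last vertex then amounts to solving a subset-sum problem.

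Passing a real parameter along lines that pivot at reflex vertices is familiar from art gallery constructions [1]. Recording exponentially many choices in the position of a path goes back to Canny and Reif [6].

## 2. The angle identity

Fix a partition T. A vertex of P is *absorbed* if it lies in the relative interior of a side of a triangle. That triangle covers an angle π at the vertex. Hence only reflex vertices can be absorbed, and each is absorbed by at most one side. Since no angle of P equals π, every vertex of P is a corner of T.

The *weight* w(p) of a Steiner point p is 1 if p lies in the relative interior of a triangle side or of an edge of P. Otherwise it is 2.

**Lemma 4** ([10]; see also [8]). *If T absorbs A vertices, then |T| = n − 2 − A + Σ_p w(p), where p ranges over the Steiner points.*

*Proof.* The triangle angles sum to |T|π. At a vertex of P they add up to the angle of P, less π if the vertex is absorbed. At a Steiner point p they add up to w(p)π. The angles of P sum to (n − 2)π. ∎

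## 3. Pocket polygons

Fix m ≥ 1. The *pivots* are the points

v_k = (2k, 2k²), 0 ≤ k ≤ m + 1.

*Lid k* is the segment v_k v_{k+1}. It has slope 2k + 1.

A *pocket polygon* is bounded above by the edge v_0 v_{m+1}, and below by a strictly x-monotone chain through all the pivots. For 0 ≤ k ≤ m, this chain has a nonempty set Q_k of vertices strictly between v_k and v_{k+1}. We require:

- **(P1)** From v_k to v_{k+1}, the edge slopes strictly increase and lie in the open interval (2k − 1, 2k + 3).
- **(P2)** The pivots v_1, …, v_m are reflex vertices.

All other vertices are then convex. *Pocket k* is the set K_k of points of P strictly below lid k. It lies in the open slab 2k < x < 2k + 2, and its closure is convex. The pockets are pairwise disjoint, and the vertices of P in K_k are exactly the points of Q_k.

Pocket polygons are star-shaped. Indeed, the line of an edge of pocket k passes on or below v_k and v_{k+1}. The lids to its left have slope at most 2k − 1, and those to its right have slope at least 2k + 3. So by (P1), this line passes on or below every pivot. Hence the convex hull of the pivots lies in the kernel of P.

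**Lemma 5.** *If a segment in P contains v_k, 1 ≤ k ≤ m, in its relative interior, then its left end lies in K_{k−1} and its right end lies in K_k.*

*Proof.* The segment is not vertical. Its slope lies between the slopes of the two edges at v_k: it is at least that of the right edge and at most that of the left edge. By (P1), it is therefore in (2k − 1, 2k + 1). So, except at v_k, the line of the segment passes strictly below both adjacent lids. In particular it passes strictly below v_{k−1} and v_{k+1}, and the segment cannot reach x = 2k ± 2. ∎

A *rail* of pocket k is a segment joining two distinct points of Q_k. A *thread* is a sequence of points p_i, …, p_j, with 0 ≤ i < j ≤ m, such that:

- p_i ∈ Q_i and p_j ∈ Q_j;
- for i < k < j, the point p_k lies in the relative interior of a rail of pocket k;
- for i < k ≤ j, the points p_{k−1}, v_k, p_k are collinear.

The next lemma accounts for all partitions, with arbitrary real Steiner points.

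**Lemma 6.** *A pocket polygon has ρ(P) ≤ n − 3 if and only if it has a thread.*

*Proof.* **From a thread to a partition.** Cut P along the segments p_{k−1}p_k. For each i < k < j, also cut along a rail containing p_k, unless that rail is an edge of P.

The cuts lie in P because the closed pockets are convex. They do not cross, because v_k and v_{k+1} lie strictly above the line of every rail of pocket k. The pieces are convex polygons below the thread and one x-monotone polygon above it. Triangulate each piece using only its vertices of angle different from π.

The pivots v_{i+1}, …, v_j are absorbed by triangles of the upper piece. The only Steiner points are p_{i+1}, …, p_{j−1}. Each has weight 1, since its rail is an edge of P or a side of a triangle below the rail. By Lemma 4, the number of triangles is at most

n − 2 − (j − i) + (j − i − 1) = n − 3.

**From a partition to a thread.** Let T be a partition with |T| ≤ n − 3.

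*Step 1: a run of pockets with one Steiner point each.* Let w_k be the total weight of the Steiner points in K_k. For a ≤ b, put

σ(a,b) = (number of absorbed pivots among v_{a+1}, …, v_b) − (w_a + … + w_b).

By Lemma 4, σ(0,m) ≥ 1. Choose a shortest interval [a,b] with σ(a,b) ≥ 1. Then a < b. For a < k ≤ b,

σ(a,b) = σ(a,k−1) + σ(k,b) + [v_k is absorbed].

By minimality, the first two terms on the right are at most 0. So both equal 0, and v_k is absorbed. In particular, w_a = −σ(a,a) = 0 and w_b = −σ(b,b) = 0. For a < k < b we get 0 = σ(a,k) − σ(a,k−1) = 1 − w_k.

Thus K_a and K_b contain no Steiner point. Each K_k with a < k < b contains exactly one Steiner point p_k, and it has weight 1.

*Step 2: the absorbing sides form a path.* For a < k ≤ b, let e_k be the side absorbing v_k, and let ℓ_k be its line. By Lemma 5, the ends of e_k are corners in K_{k−1} and K_k. Hence ℓ_{a+1} meets Q_a, and ℓ_b meets Q_b.

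Choose a ≤ i < j ≤ b, with j − i minimal, such that ℓ_{i+1} contains a point of Q_i and ℓ_j contains a point of Q_j. These two points will be the ends of the thread. For i < k < j, minimality implies

neither ℓ_k nor ℓ_{k+1} meets Q_k.  (1)

So the right end of e_k and the left end of e_{k+1} are both p_k. This gives all the required collinearities.

*Step 3: the path turns on rails.* Let i < k < j. Since p_k has weight 1, it lies in the relative interior of a segment f that is a triangle side or an edge of P. Near p_k, one open side of f belongs to the interior of a triangle or to the exterior of P, so it meets no triangle side.

Therefore e_k and e_{k+1} lie in a common closed half-plane bounded by the line of f. This half-plane contains v_k and v_{k+1}. Since p_k lies strictly below the relative interior of lid k, the line of f is not vertical, and it passes on or below both pivots.

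The segment f does not contain v_k in its relative interior. Otherwise f would be the unique side e_k absorbing v_k, but p_k is an end of e_k. The same holds for v_{k+1}. Hence f ⊆ K_k ∪ {v_k, v_{k+1}}.

The ends of f are corners different from p_k, so they lie in Q_k ∪ {v_k, v_{k+1}}. They are not both pivots, because p_k is not on the lid. If exactly one were a pivot, then f would lie on ℓ_k or ℓ_{k+1}, and its other end would contradict (1). So both ends lie in Q_k, and f is a rail. ∎

## 4. Encoding a sum in a pocket polygon

We use the following problem.

**Choice Sum.** Given finite nonempty sets M_1, …, M_N of rationals in [1,2] and a rational τ ∈ [N,2N], decide whether there are μ_j ∈ M_j with μ_1 + … + μ_N = τ.

Let B be the maximum of Σ|M_j|, of all denominators in the instance, and of a sufficiently large absolute integer constant. All constants hidden in O and Ω in this section are absolute.

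**Proposition 7.** *From an instance of Choice Sum one can construct, in time polynomial in its binary length, a pocket polygon that has a thread if and only if the instance has a solution. The polygon has 8N + 2 + 4Σ|M_j| vertices, of which 4N are reflex and no three are collinear. Its coordinates are O(N²) and have a common denominator B^{O(1)}.*

### 4.1 Local coordinates

Let o_k = (2k + 1, 2k² + 2k). In pocket k we use the affine coordinates

[s,u] = o_k + (s, (2k+1)s + u).

Then v_k = [−1,1] and v_{k+1} = [1,1]. Condition (P1) says that the slopes du/ds strictly increase and lie in (−2,2).

For p = [s,u] with |s| < 1, define

in(p) = (s + u)/(1 + s),  out(p) = (s − u)/(1 − s).

In the original coordinates, the segment v_k p has slope 2k + in(p), and the segment p v_{k+1} has slope 2k + 2 + out(p). So, for points p_{k−1} and p_k in consecutive pockets,

p_{k−1}, v_k, p_k are collinear ⇔ out(p_{k−1}) = in(p_k).  (2)

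Similarly, let q be the last vertex of Q_{k−1} and q′ the first vertex of Q_k. Then v_k is reflex if and only if out(q) > in(q′).

### 4.2 The construction

We use two kinds of pockets.

**Gates.** A gate has one or two vertices, both on its *guide line* u = 0. We say that the point [1/y, 0] has *value* y. At this point,

in = 1/(y + 1),  out = 1/(y − 1).

**Switches.** A switch is specified by a finite set of *multipliers* in [1/2, 2]. Each multiplier λ has the *guide line*

u = θs, where θ = (λ − 1)/(λ + 1) ∈ [−1/3, 1/3].

The switch has two vertices on each guide line. They are the points where it meets the parabola u = (6s² − 1)/5, which passes through both pivots.

**Layout.** Put m = 4N, L = B^{10} and W_j = 20(2N − j).

| Pocket | Type | Specification |
|---|---|---|
| 0 | terminal gate | one vertex, of value L |
| 4j − 3, for 1 ≤ j ≤ N | switch | multipliers 1/μ for μ ∈ M_j |
| 4j − 2, for 1 ≤ j ≤ N | wide gate | vertices of values L/4 and 2L |
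| 4j − 1, for 1 ≤ j ≤ N | switch | multipliers μ for μ ∈ M_j |
| 4j, for 1 ≤ j < N | narrow gate | vertices of values L − W_j and L + W_j |
| 4N | terminal gate | one vertex, of value L − 4N − 4τ |

To obtain small rational coordinates, we will slide each vertex of a non-terminal pocket along its guide line, changing s by at most δ = B^{−21}. This changes the value of a gate vertex by O(δL²) < 1. Sections 4.3 and 4.4 apply to every such choice of positions, and Section 4.5 makes the choice.

### 4.3 The result is a pocket polygon

In a gate, the vertices have 0 < s = O(1/L). The successive local slopes are −1 + O(1/L), then 0 if there are two vertices, then 1 + O(1/L). So (P1) holds.

In a switch, before sliding, the vertices solve g(s) = θ, where g(s) = (6s − 1/s)/5. The function g is odd and increases for s > 0. Moreover, g(1/4) = −1/2 and g(3/5) = 29/75 > 1/3. Each guide line therefore has one vertex with s < 0 and one with s > 0, and both satisfy

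1/4 < |s| < 3/5.  (3)

These inequalities hold with a constant margin, so they survive the sliding.

Distinct elements of M_j differ by at least B^{−2}. Hence distinct slopes θ in a switch differ by Ω(B^{−2}). So do the s-coordinates of distinct vertices, since g′ is bounded on the range (3).

The chord of the parabola between s and s′ has slope 6(s + s′)/5. Before sliding, consecutive edge slopes therefore increase by Ω(B^{−2}), and all have absolute value less than (6/5)(8/5) = 48/25. Sliding changes each slope by O(δB²). So (P1) holds.

The first vertex of a switch has in = (1+θ)s/(1+s) < −1/6. Its last vertex has out = (1−θ)s/(1−s) > 1/6. At a gate vertex, both in and out are O(1/L). Since gates and switches alternate, (P2) holds.

### 4.4 Threads correspond to solutions

Every point of a thread that lies in a gate is on the guide line and has value at least L/5.

**Lemma 8.** *Consider a switch. Let p and p″ be points on the guide lines of the preceding and following gates, with values y, y″ ≥ L/5.*

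*(a) No vertex q of the switch satisfies in(q) = out(p) or out(q) = in(p″).*

*(b) Some point p′ in the relative interior of a rail of the switch satisfies in(p′) = out(p) and out(p′) = in(p″) if and only if*

y″ + 2 = λ(y − 2)  (4)

*for some multiplier λ of the switch.*

*Proof.* Both out(p) and in(p″) are positive and O(1/L). By (3), a switch vertex has |s ± u| ≥ 1/6, and so |in| ≥ 1/12 and |out| ≥ 1/12. This proves (a).

Suppose p′ = [s,u] is as in (b). Then s + u and s − u are O(1/L), so s and u are O(1/L). Let the rail have ends q_1 = [s_1, θ_1 s_1] and q_2 = [s_2, θ_2 s_2]. In local coordinates,

s_1 s_2 (θ_2 − θ_1) = det(q_1, q_2) = det(p′, q_2 − q_1) = O(1/L) = O(B^{−10}).

If θ_1 ≠ θ_2, the left side has absolute value Ω(B^{−2}), which is impossible. So the rail lies on a guide line, and p′ = [s, θs]. Also s ≠ 0, since in(p′) ≠ 0.

For such a point, the two equations in (b) read

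1/s = (1 + θ)(y − 1) − 1 = (1 + θ)(y − 2) + θ,

1/s = (1 − θ)(y″ + 1) + 1 = (1 − θ)(y″ + 2) + θ.

Since λ = (1+θ)/(1−θ), they imply (4).

Conversely, if (4) holds, the two equations define the same number s = O(1/L). By (3), the point [s, θs] lies strictly between the two vertices on its guide line. ∎

**From a thread to a solution.** Suppose a thread exists. We first locate its ends.

By (2) and Lemma 8(a), neither end lies in a switch.

Suppose an end lies in a wide gate. Then the thread passes through an adjacent switch and reaches a gate whose index is divisible by 4. Its value there is L + O(N). By (4), its value in the wide gate is L/μ + O(N) for some μ ∈ [1,2]. But the vertices of the wide gate have values within 1 of L/4 and 2L, a contradiction.

So both ends lie in pockets with index divisible by 4. Let y_j be the value of the thread in pocket 4j, when defined. If the thread runs from pocket 4j − 4 to pocket 4j, it uses multipliers 1/ν_j and μ_j with ν_j, μ_j ∈ M_j. Applying (4) twice gives

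y_j = (μ_j/ν_j)(y_{j−1} − 2) − 4μ_j − 2.

If μ_j ≠ ν_j, then |y_j − y_{j−1}| = Ω(L/B²) = Ω(B^8). This is impossible, since both values are L + O(N) and N ≤ B. Hence μ_j = ν_j, and

y_j = y_{j−1} − 4 − 4μ_j.  (5)

In particular, |y_j − y_{j−1}| ≤ 12.

Suppose the thread starts at a vertex of the narrow gate 4j. Then

|y_{j+1} − L| ≥ W_j − 1 − 12 = W_{j+1} + 7.

But a thread point in pocket 4j + 4 has value within W_{j+1} + 1 of L. This includes the last pocket, because 4N + 4τ ≤ 12N < W_N. This contradiction shows that the thread starts in pocket 0, with y_0 = L.

Now |y_j − L| ≤ 12j < W_j − 1, so the thread cannot end at a vertex of a narrow gate. It therefore ends in pocket 4N. Summing (5) gives

L − 4N − 4Σμ_j = y_N = L − 4N − 4τ,

so Σμ_j = τ.

**From a solution to a thread.** Given a solution (μ_j), put y_0 = L and define y_j by (5). Choose the point of value y_j in pocket 4j, and the point of value z_j = (y_{j−1} − 2)/μ_j − 2 in pocket 4j − 2.

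The first and last points are the terminal vertices. The others lie strictly between the two vertices of their gates, because |y_j − L| ≤ 12j < W_j − 1 and z_j = L/μ_j + O(N). Equation (4) holds at every switch, with λ = 1/μ_j or λ = μ_j. Lemma 8(b) supplies the remaining points of a thread.

### 4.5 Small coordinates and no collinear vertices

The points o_k, k ∈ ℤ, are the corners of a convex chain. The edge o_{k−1}o_k has slope 2k and midpoint v_k. Three points of this chain are collinear only if they lie on a common edge. So any three of the points o_0, o_m, v_0, …, v_{m+1} have a nonzero integer orientation determinant. Replacing o_0 and o_m by the terminal vertices changes these determinants by O(N²/L) < 1. Thus no three of the pivots and terminal vertices are collinear.

A guide line of a non-terminal pocket k passes through o_k with slope in [2k + 2/3, 2k + 4/3]. It therefore passes at least 2/3 below every pivot, and at least 2/3 below o_0 and o_m. So it contains no pivot or terminal vertex. These guide lines have pairwise distinct slopes, and each is to carry exactly two vertices.

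Let D be B^{30} times the product of the numerators of the two terminal values. Then D = B^{O(1)}, and the pivots and terminal vertices lie on the grid (ℤ/D)².

The local slope of a guide line has a denominator b ≤ 3B. Its points with s ∈ (b/D)ℤ lie on the grid. Each remaining vertex therefore has Ω(δD/B) = Ω(B^8) permitted grid positions.

Place these vertices one at a time. Avoid all other guide lines, and all lines through two vertices already placed. The guide line of the current vertex contains at most one placed vertex, so it differs from all the forbidden lines. Hence only O(n²) = O(B²) positions are excluded.

We find a valid position in polynomial time by approximating the original position, which is at worst a quadratic irrational, and testing O(n²) nearby candidates. This proves Proposition 7. ∎

## 5. The lower bounds

**Proof of Theorem 1.** We reduce from satisfiability of formulas in which each clause has at most three literals and each variable occurs at most three times. Any 3-SAT formula can be brought to this form with a linear increase in size, by giving each occurrence its own variable and adding a cycle of implications [13]. As in Wojtczak [15], we use reciprocals of primes to keep the numbers small.

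Let the formula have h variables and c clauses. Assign the first c primes greater than 3 to the clauses, writing π_C for the prime of clause C. For a literal x, put

β(x) = Σ_{C∋x} 1/π_C ≤ 3/5.

The Choice Sum instance has N = h + c sets and target τ = h + 2c:

- for each variable x, the set {1 + β(x), 1 + β(¬x)};
- for each clause C, the set {2 − 1/π_C, 2 − 2/π_C, 2 − 3/π_C}.

A choice from these sets corresponds to a truth assignment together with numbers a_C ∈ {1,2,3}. If t_C ∈ {0,1,2,3} counts the true literals of C, the chosen elements sum to

τ + Σ_C (t_C − a_C)/π_C.

If this equals τ, then clearing denominators shows that π_C divides t_C − a_C for every C. Since π_C ≥ 5, this forces t_C = a_C ≥ 1. Conversely, a satisfying assignment gives a solution with a_C = t_C.

All denominators are products of at most three primes of polynomial size, so B = N^{O(1)}. Apply Proposition 7 and Lemma 6, and scale the polygon by the common denominator. The result has n = Θ(N) vertices and all the stated properties. It has ρ(P) ≤ n − 3 if and only if the formula is satisfiable. ∎

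**Corollary 9.** *For every fixed 0 < ε < 1, it is NP-hard to distinguish ρ(P) = n − 2 from ρ(P) ≤ n − 2 − n^{1−ε}.*

*Proof.* Let the unscaled polygon above have n_0 vertices. Repeat its sequence of pockets t = n_0^{⌈1/ε⌉} times, keeping the local coordinates. Then n ≤ tn_0, so t ≥ n^{1−ε}.

Where two copies meet, the adjacent terminal vertices have out = 1/(L − 4N − 4τ − 1) > 1/(L + 1) = in. So the pivot between them is reflex, and they do not form a thread. No thread passes through a terminal gate, since such a gate has no rail.

If the formula is unsatisfiable, there is therefore no thread, and ρ(P) = n − 2. If it is satisfiable, there are t threads in disjoint sets of pockets. Cutting along all of them as in Lemma 6 saves t triangles. ∎

**Proof of the lower bounds in Theorem 2.** By the sparsification lemma [9], ETH implies that for some η > 0 the formulas above cannot be decided in time O(2^{ηN}). Since n = Θ(N), this excludes running time O\*(2^{o(n)}).

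For the bound in r, we group the choices, following Pătraşcu and Williams [12]. Fix an integer k. Add sets {1}, increasing τ by 1 each time, until k divides N. Split the sets into k groups of g = N/k sets. Replace each group by the set of all averages obtained by choosing one element from each of its sets, and replace τ by τ/g.

This is an equivalent Choice Sum instance with k sets. Each has at most 3^{N/k} elements, and each element has N^{O(1)} bits. Proposition 7 gives a polygon with r = 4k and n = O(k·3^{N/k}).

An O\*(f(r)·n^{o(r)}) algorithm would decide the formula in time 2^{(o(k)+O(1))N/k}·N^{O(1)}, for every fixed k. For large k this contradicts ETH. ∎

## 6. Algorithms

We use two tools.

**Winding numbers,** as in [8]. Consider formal sums of directed segments, with the relation xy + yz = xz whenever x, y, z are collinear (coincident points allowed). Write ∂(xyz) = xy + yz + zx, which is 0 for a collinear triple. Orient ∂P counterclockwise. If counterclockwise triangles Δ_i satisfy Σ∂Δ_i = ∂P, then additivity of winding numbers shows that their indicator functions sum to that of P almost everywhere. Thus:

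**(W)** Counterclockwise triangles whose boundaries sum to ∂P form a partition of P.

**Sign vectors** (Basu, Pollack and Roy [5]):

**(S)** Given q integer polynomials of degree at most d in k variables, where d ≥ 2, all sign vectors that they attain on ℝ^k can be listed in time O\*((qd)^{O(k)}).

For a partition T, let G(T) be the plane graph whose vertices are the corners, and whose edges are the pieces of sides between consecutive corners. It is simple and connected, and has at most 3|T| vertices. Its bounded faces are the triangles, and every face is bounded by a cycle.

### 6.1 Time 2^{O(n)}

Connected simple plane graphs with at most 3n vertices have efficiently decodable encodings with O(n) bits [14]. So we can list them in time 2^{O(n)}. Keep those whose faces are all bounded by cycles.

In all possible ways, mark three vertices on each bounded face and n vertices on the outer face. Marks are made separately for each face. Identify the outer marked vertices with the vertices of P, in counterclockwise order. The total length of the faces is O(n), so there are 2^{O(n)} marked graphs.

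Treat the positions of all other graph vertices as unknowns, and impose two conditions:

- On each bounded face, the three marked vertices, in their order around the face, form a counterclockwise triangle.
- On each face, every unmarked vertex is collinear with the preceding and the following marked vertex.

For any solution, summing the boundaries of the bounded faces and applying (W) gives a partition with one triangle per bounded face. Conversely, an optimal partition T gives a solution for a marking of G(T). So ρ(P) is the least number of bounded faces for which the system is solvable.

There are O(n) conditions of degree at most 2. Replace each inequality F > 0 by z²F − 1 = 0 with a new variable z, and sum the squares of all equations. This gives one polynomial of degree at most 8 in O(n) variables. By (S), we can test whether it has a real zero in time O\*(2^{O(n)}).

### 6.2 A dynamic program

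We first turn G(T) into a combinatorial triangulation. Consider each triangle side that has vertices of G(T) in its relative interior. Join its ends by a new curved edge inside its triangle, and triangulate the region cut off by a fan from one end of the side. Do the same in the outer face for each edge of P that contains Steiner points.

The result is a triangulated disk H(T), possibly with parallel edges, whose boundary cycle has vertex set V. Its faces are the triangles of T together with some faces whose three vertices are collinear. The *height* of T is the largest distance in H(T) from a vertex to V.

The next lemma extends the dynamic program of da Fonseca [8] from single links to paths.

**Lemma 10.** *Given a list of points Z ⊇ V and an integer h ≥ 1, one can compute a partition with corners in Z that is no larger than any partition with corners in Z and height at most h. The algorithm takes |Z|^{O(h)} steps and accesses the points only through orientations of triples.*

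*Proof.* Let a_0, …, a_{n−1} be the vertices of P in counterclockwise order. A *tether* consists of an index i and a polygonal path that starts at a_i and visits at most h further points of Z. Its last point is its *tip*.

A *state* is a pair (t,t′) of tethers with indices i ≤ i′. It is *elementary* if either

- i = i′ and one path extends the other by one point, or
- i′ = i + 1 and both paths have length zero.

Let t″ be a tether with index in [i,i′], and let x, x′, x″ be the tips of t, t′, t″. We may *split* (t,t′) into (t,t″) and (t″,t′) if the triple x, x″, x′ is counterclockwise, at cost 1, or collinear, at cost 0.

A *derivation* is a finite tree of splits whose leaves are elementary. The *root state* consists of the length-zero tethers at a_0 and a_{n−1}. We compute a cheapest derivation of the root state.

There are |Z|^{O(h)} states and splits. A cheapest derivation need not repeat a state along a root-to-leaf path. So it suffices to relax all splits for as many rounds as there are states. We recover the triangles by expanding only states of positive cost.

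*Every derivation gives a partition.* Regard each tether as the sum of its directed segments, and put

γ(t,t′) = (a_i a_{i+1} + … + a_{i′−1} a_{i′}) + t′ + x′x − t.

This is 0 for elementary states and ∂P for the root state. For a split,

γ(t,t′) = γ(t,t″) + γ(t″,t′) + ∂(x x″ x′).

By (W), the splits of cost 1 in a derivation of the root state form a partition.

*Every partition T with corners in Z and height at most h gives a derivation of cost |T|.* Take a breadth-first forest of H(T) rooted at V. It assigns a tether to every vertex. Cut the disk H(T) open along the forest. Each tree meets the boundary only at its root, and the forest is spanning. So the result is a triangulated combinatorial polygon with no interior vertices.

List its boundary vertices counterclockwise, starting just after the edge a_{n−1}a_0. Their tethers have nondecreasing indices. Consecutive tethers form elementary states, and the first and last form the root state. Reading the triangulation inward from the edge a_{n−1}a_0 gives a derivation with one split per face. Its cost is |T|. ∎

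### 6.3 Time n^{O(r)}

An optimal partition has at most n − 2 triangles. By Lemma 4, it satisfies Σw(p) ≤ A ≤ r. So it has at most r Steiner points, and hence height at most r.

Let Z consist of V and r points with unknown coordinates. The orientations of triples of Z are the signs of O(n³) polynomials of degree at most 2 in 2r variables. By (S), we can list all attainable sign vectors in time O\*(n^{O(r)}).

For each sign vector, run Lemma 10 with h = r. Every output is the size of a partition of P. The sign vector of a list that contains the corners of an optimal partition gives the output ρ(P). This completes the proof of Theorem 2. ∎

### 6.4 Proof of Theorem 3

Let T be a minimum partition with corners in Z. We peel it into layers, in the spirit of Baker [4]. Layer 1 consists of the triangles that meet ∂P. Layer k + 1 consists of the remaining triangles that meet a triangle of layer k.

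For k ≥ 1, let T_k be the set of triangles in layers beyond k. Let S_k be the set of corners of T that lie both on a triangle of layer k and on a triangle of layer k + 1. The triangles containing a given point belong to at most two consecutive layers, so the sets S_k are disjoint.

The boundary of the union of T_k consists of edges of G(T) with both ends in S_k. Extending these edges to a triangulation of the point set S_k partitions this union into at most 2|S_k| triangles with corners in S_k. By optimality of T,

|T_k| ≤ 2|S_k|.

For l > k, each point of S_l lies only on triangles of T_k, so it is a corner of one of them. Writing X_k = Σ_{l≥k} |S_l|, we obtain

X_{k+1} ≤ 3|T_k| ≤ 6|S_k| = 6(X_k − X_{k+1}).

Thus X_{k+1} ≤ (6/7)X_k. Since X_1 ≤ 3|T|, it follows that

|S_k| ≤ 3(6/7)^{k−1}|T|.

Choose k = O(log(1/ε)) such that 6(6/7)^{k−1} ≤ ε. Replace T_k by the at most 2|S_k| triangles described above. The new partition T′ has corners in Z, at most (1+ε)|T| triangles, and at most k + 1 layers.

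In H(T′), two vertices on the boundary of the same triangle are at distance at most 3, and a vertex on ∂P is at distance at most 1 from V. A triangle that meets another triangle, or meets ∂P, shares a vertex of G(T′) with it. Hence T′ has height at most 3(k + 1) + 1.

Lemma 10 now gives the approximation scheme. Since ρ_Z(P) < n, taking ε = 1/n gives the exact optimum. ∎

## 7. Open questions

We do not know whether the decision problem lies in NP. The irrational Steiner points of [10] rule out the obvious certificate.

We also do not know whether the unrestricted problem has a polynomial-time approximation scheme. By Theorem 3, it would suffice to construct in polynomial time, for each fixed ε, a set Z with ρ_Z(P) ≤ (1+ε)ρ(P).
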